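# Water waves with beaches and floating bodies: local well-posedness for all acute contact angles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the incompressible Euler equations with a free surface and no surface tension. The surface meets a curved sea bed and finitely many freely floating rigid bodies along moving contact lines. Under the Taylor sign condition, we prove local existence, uniqueness and continuous dependence for compatible data with arbitrary acute contact angles. The dimension is arbitrary, vorticity is allowed, and the data need not decay at infinity. The compatibility conditions are automatic for smooth data with small angles. For all acute angles, we also justify F. John's linear model as the first-order approximation of the nonlinear problem.

## 1. Introduction

### 1.1. Previous results

When the free surface touches no solid, local well-posedness is well understood; see for instance [Wu1, Li, IPTT]. With a contact line, the best results I know are the following.

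* **Flat vertical walls.** Alazard, Burq and Zuily [ABZ] treat canals and rectangular basins by reflection. The contact angle is exactly $\pi/2$.
* **Beaches.** De Poyferré [dP] proves a priori estimates in bounded domains of $\mathbb R^n$, for angles below $\pi/(n+1)$, and leaves existence open. The recent accounts in [LP, HLW] still record only these estimates.
* **Degenerate corners.** The two-dimensional works [KW, Wu2, CEG, Mi] concern a different regime, in which the Taylor coefficient vanishes at the corner.
* **Surface tension.** In two dimensions, with surface tension and a friction law at the contact points, well-posedness for acute angles is due to Ming and Wang [MW]. Huang, Li and Wang [HLW] treat the compressible case.
* **Floating bodies.** John's *linearized* problem [Jo] is well posed in two dimensions, by Lannes and Ming [LM] for fixed bodies and Lannes and Paulsen [LP] for a free body. Nonlinear results concern reduced models such as the shallow water equations [La, IL].

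To my knowledge, the theorems below are the first general existence results for the nonlinear beach problem without surface tension, and for the floating body problem with the full Euler equations. This is so even in two dimensions.

### 1.2. Setting

Let $n\ge2$ and $0<\gamma<1$. Hölder spaces consist of bounded functions and carry their uniform norms.

The solids are a fixed set $S_0$ and finitely many (possibly no) compact bodies $S_1,S_2,\dots$. They are closures of open sets and lie at positive distance from each other. The signed distance $\mathsf d_i$ to $\partial S_i$ has bounded derivatives of all orders in a uniform neighbourhood of $\partial S_i$. Each body has a mass density bounded above and below.

The initial fluid domain $\Omega\subset\mathbb R^n$ is connected, disjoint from the solids, and possibly unbounded. Put $\Gamma_i=\partial\Omega\cap S_i$ and $\Gamma=\bigcup\Gamma_i$. The free surface is $\Sigma=\overline{\partial\Omega\setminus\Gamma}$, and $\nu$ is the outer normal. We assume:

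* **(G1)** In a ball of fixed radius around each boundary point, $\Omega$ is $\{\phi_1<0\}$ or $\{\phi_1<0,\ \phi_2<0\}$. The $\phi_j$ are uniformly $C^{2,\gamma}$, with uniformly linearly independent gradients. In the first case the boundary piece lies in $\Sigma$ or in $\Gamma$. In the second, the two faces are $\Sigma$ and $\Gamma$.
* **(G2)** Every point of $\Omega$ is joined to $\Sigma$ by a path in $\overline\Omega$ of bounded length. Also $\operatorname{dist}(y,S_i)\ge c\min(1,\operatorname{dist}(y,\Gamma_i))$ on $\Omega$.
* **(G3)** The contact angle $\omega$, measured in the fluid along $\Sigma\cap\Gamma$, satisfies $\bar\omega:=\sup\omega<\pi/(2+\gamma)$.

Any $\bar\omega<\pi/2$ is allowed, by taking $\gamma$ small. A gently sloping beach qualifies, and so does a ball that floats more than half submerged.

Let $Y$ be the space of vector fields on the disjoint union $\overline\Omega\sqcup S_1\sqcup S_2\sqcup\cdots$ that are $C^{1,\gamma}$ on $\overline\Omega$ and affine on each body. Let $\langle\cdot,\cdot\rangle$ be the $L^2$ product with respect to mass, the fluid having density $1$. Let $\mathcal P=\{p\in C^{1,\gamma}(\overline\Omega):p|_\Sigma=0\}$.

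For each body, choose a basis of the infinitesimal rigid motions. Cut off each basis field to a smooth, compactly supported, divergence-free field that is unchanged near that body and vanishes near the other solids. (Write it as the divergence of an antisymmetric matrix and cut off the matrix.) Call these fields $e_1,\dots,e_\ell$, and write $z\cdot e=\sum z_je_j$.

The unknowns are the flow map $X(t)\in\mathrm{id}+Y$ and the Lagrangian pressure $p(t)\in\mathcal P$. Write $M=DX$ in $\Omega$. Let $X^{(i)}$ be the affine map of body $i$, with $X^{(0)}=\mathrm{id}$. Define
$$
\mathcal C(X,b,p)=\Big(M^Tb+\nabla p,\ \ \det M-1,\ \ \mathsf d_i\big((X^{(i)})^{-1}X\big)\big|_{\Gamma_i},\ \ (DX^{(i)})^TDX^{(i)}-I,\ \ \langle b,e_j(X)\rangle\Big).
$$
With $\mathbf g=(0,\dots,0,g)$ and an external acceleration $f(t)\in Y$, the equations of motion for $X$ near the identity are
$$
\mathcal C(X,b,p)=0,\qquad b=X_{tt}+\mathbf g-f. \tag{1}
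$$
Unless stated otherwise, $f=0$.

The first two components are the Euler equations for $u=X_t\circ X^{-1}$ and $P=p\circ X^{-1}$. The next two say that the fluid slips along the solids and that the bodies are rigid. The last is Newton's law for force and torque. Indeed, if $e_j$ belongs to body $i$ and $N$ is the outer normal of the fluid, then
$$
\int_{X(\Gamma_i)}P\,e_j\cdot N=\int_{X(\Omega)}\nabla P\cdot e_j=-\int_\Omega b\cdot e_j(X).
$$

A *formal solution of order* $K\le\infty$ is a pair $(X^a,p^a)$, smooth in $t\in[0,1]$ with values in $(\mathrm{id}+Y)\times\mathcal P$, such that
$$
\partial_t^j\,\mathcal C(X^a,X^a_{tt}+\mathbf g,p^a)\big|_{t=0}=0\qquad (j\le K).
$$
An initial velocity $u_0\in Y$ is *compatible to order* $K$ if there is such a pair with $X^a(0)=\mathrm{id}$ and $X^a_t(0)=u_0$.

This is the usual compatibility condition for an initial-boundary value problem: the time derivatives at $t=0$, computed from the equations, must lie in the solution space. It is necessary for the existence of a solution in $C^{K+2}_tY$. The initial pressure $p_0=p^a(0)$ is determined by the data (see §6). The *Taylor condition* is $\inf_\Sigma(-\partial_\nu p_0)>0$.

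### 1.3. Results

Put $m=2n+8$, $k_0=m+4$ and $K(k)=36(k+m)+2$.

**Theorem 1.** *Assume (G1)–(G3), and let $k_0\le k\le\infty$. Let $u_0$ be compatible to order $K=K(k)$ and satisfy the Taylor condition. Then there is $T>0$ with the following properties.*

1. *System (1) has a solution with $X(0)=\mathrm{id}$, $X_t(0)=u_0$ and $(X-\mathrm{id},p)\in C^k([0,T];Y\times\mathcal P)$.*
2. *It is the only solution with these data and $X-\mathrm{id}\in C^{k_0}([0,T];Y)$.*
3. *Let $k<\infty$. Consider another formal solution of order $K$, not necessarily starting at the identity, at small distance $d$ from $(X^a,p^a)$ in $C^{K+2}_t(Y\times\mathcal P)$. Its initial position and velocity give a solution $\tilde X$ on $[0,T]$, and $\sup_t\|\tilde X-X\|_Y\le Cd$.*

Thus, under the Taylor condition, a solution in $C^\infty_tY$ exists if and only if the data are compatible to infinite order. The next two theorems have no compatibility hypothesis.

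**Theorem 2 (arbitrary smooth data, small angles).** *Assume (G1) and (G2), with faces that are uniformly $C^\infty$, and let $\bar\omega\le\pi/(2K(k_0)+6)$. Let $u_0$ have bounded derivatives of all orders. Suppose it is divergence free in $\Omega$, rigid on the bodies, and has the same normal component on $\Gamma$ as the solid. If the Taylor condition holds, then Theorem 1 applies with $k=k_0$.*

An *equilibrium* is a configuration with $g>0$, $\Sigma\subset\{y_n=0\}$ and $\Omega\subset\{y_n<0\}$, for which $(X,p)=(\mathrm{id},-gy_n)$ solves (1). For irrotational motions, the linearization of (1) at an equilibrium is John's model.

**Theorem 3 (all acute angles, near equilibrium).** *Consider an equilibrium satisfying (G1)–(G3), and any $T>0$. For all small $\varepsilon$ the following hold, with $O(\varepsilon^2)$ measured in $C([0,T];Y)$.*

1. *Let $f\in C^\infty([0,T];Y)$ vanish to infinite order at $t=0$. Then (1) with force $\varepsilon f$ has a $C^\infty_tY$ solution on $[0,T]$ starting from rest. It equals $\mathrm{id}+\varepsilon\xi+O(\varepsilon^2)$, where $\xi$ solves the linearized problem with force $f$.*
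2. *Let $\xi\in C^\infty([-1,T];Y)$ solve the unforced linearized problem. Then there is an exact unforced $C^\infty_tY$ solution $X=\mathrm{id}+\varepsilon\xi+O(\varepsilon^2)$ on $[0,T]$.*

By Lemma 6 below, part 2 applies to every finite sum of time-harmonic solutions of John's model with uniformly locally $H^1$ potentials. This includes sloshing modes and non-decaying scattering solutions. It provides many infinitely compatible data at every acute angle.

Acuteness cannot simply be dropped.

**Proposition 4.** *Let $n=2$. Consider an equilibrium that near $0$ is $\Omega=\{y_1>0,\ y_2<0\}$, with fixed wall $\{y_1=0\}$. Let $f=(\varphi(t),0)$. If (1) has a solution from rest with $X\in C^2_tC^1$ and $p(t)\in C^1$ up to the corner, then $\varphi\equiv0$.*

**Limitations.** Right and obtuse angles are not covered. For finite $k$, time derivatives are lost. The constants are not optimized, and the angle in Theorem 2 is far smaller than the one in the a priori estimates of [dP].

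### 1.4. Method

Two ideas come from [ABZ].

The first is that a corner does no harm if the Cauchy theory works below the regularity at which the corner is seen. We keep the spatial regularity fixed at $C^{1,\gamma}$ and put all higher regularity in time. A Nash–Moser iteration then needs smoothing in time only.

The second is the treatment of non-decaying data: cut them into unit cells, prove decay away from each cell using the finite-depth Poincaré inequality, and sum. We apply this to the evolution problem itself. Each power of decay costs one time derivative.

The main new step is to solve all instantaneous constraints exactly, by an ordinary inverse function theorem (§3). This keeps $b$ normal to the free surface throughout the iteration, which the energy estimate requires.

Time derivatives were used at contact lines in [dP, LM]. The Lagrangian Nash–Moser approach and the variable $W$ below follow Lindblad [Li], and $r$ is Alinhac's good unknown [Al]. The chart in §3 is modelled on Minty's parametrization of monotone graphs. Smoothness in time of Hölder flows without a free surface is known from [Ch, GST].

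## 2. Elliptic tools

Write $\|\cdot\|_{j,\gamma}$ and $\|\cdot\|_\gamma$ for Hölder norms. Write $\|\cdot\|_{ul}$ for the supremum of the $L^2$ norms over unit balls. For elements of $Y$, these norms include the finite-dimensional body part.

Fix a ball $B_R$ containing the $1$-neighbourhood of the supports of the $e_j$. For $q\in\mathbb Z^n$ set
$$
\rho_q(y)=1+|\iota(y)-\iota(q)|,\qquad \iota(y)=(1-R/|y|)_+\,y .
$$
Then $|\nabla\rho_q|\le1$, $\rho_q\asymp1+|y-q|$, and $\rho_q$ is constant on $B_R$.

Chain local Poincaré inequalities along the paths in (G2). For positive weights with $|\nabla\zeta|\le(n+2)\zeta$, this gives
$$
\|\zeta r\|_{L^2(\Omega)}\lesssim\|\zeta r\|_{L^2(\Sigma)}+\|\zeta\nabla r\|_{L^2(\Omega)},\qquad
\|r\|_\infty\lesssim\|r\|_{L^\infty(\Sigma)}+\|\nabla r\|_\infty. \tag{2}
$$

Let $(\operatorname{curl}\alpha)_{jk}=\partial_j\alpha_k-\partial_k\alpha_j$, and let $Z=\{\alpha\in C^\gamma(\overline\Omega;\mathbb R^n):\operatorname{curl}\alpha\in C^\gamma\}$.

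**Lemma 5.** *Every $\alpha\in Z$ can be written as $v+\nabla\phi$ with $\|v\|_{1,\gamma}+\|\phi\|_{1,\gamma}\lesssim\|\alpha\|_Z$.*

*Proof.* Regard $\alpha$ as a one-form. By a partition of unity and $C^{2,\gamma}$ charts, we may assume it has bounded support in a half space or a quadrant.

Extend it across a face $\{x_n=0\}$ by $3R_1^*\alpha-2R_2^*\alpha$, where $R_j(x',x_n)=(x',-jx_n)$. Both the form and its piecewise exterior derivative are continuous across the face. Hence the distributional derivative has no surface term. After one or two extensions, $\alpha$ and $\operatorname{curl}\alpha$ lie in $C_c^\gamma(\mathbb R^n)$. Now
$$
\alpha_k=\partial_k\Delta^{-1}\operatorname{div}\alpha+\sum_j\Delta^{-1}\partial_j(\operatorname{curl}\alpha)_{jk},
$$
and Schauder's estimate gives the decomposition. Multiply by a cutoff equal to $1$ on the support of $\alpha$, using $\chi\nabla\phi=\nabla(\chi\phi)-\phi\nabla\chi$, and sum the pieces. ∎

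Applied to functions, the same reflections give an extension operator to $\mathbb R^n$ that is bounded for both $\|\cdot\|_{1,\gamma}$ and $\|\cdot\|_{ul}$.

**Lemma 6.** *(a) Let $F\in C^\gamma$, $c,h_\Sigma\in C^{1,\gamma}(\Sigma)$ and $h_\Gamma\in C^{1,\gamma}(\Gamma)$. Every weak solution $u\in H^1_{ul}$ of*
$$
\Delta u=F,\qquad \partial_\nu u+cu=h_\Sigma\ \text{ on }\Sigma,\qquad \partial_\nu u=h_\Gamma\ \text{ on }\Gamma
$$
*lies in $C^{2,\gamma}(\overline\Omega)$. If $\inf c>0$, there is exactly one such solution, and $\|u\|_{2,\gamma}\lesssim\|F\|_\gamma+\|h_\Sigma\|_{1,\gamma}+\|h_\Gamma\|_{1,\gamma}$.*

*(b) Suppose the faces are uniformly smooth, $l\ge2$ and $l+\gamma<\pi/(2\bar\omega)$. For $F\in C^{l-2,\gamma}$ and $h_\Gamma\in C^{l-1,\gamma}$, the problem $\Delta u=F$, $u|_\Sigma=0$, $\partial_\nu u|_\Gamma=h_\Gamma$ has a solution in $C^{l,\gamma}$.*

No relation between $h_\Sigma$ and $h_\Gamma$ is required at the edge.

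*Proof. Step 1: weak solutions.* We argue as in [ABZ]. Let $\inf c>0$, and split the data into pieces supported near the points $q\in\mathbb Z^n$. By (2) and Lax–Milgram, each piece has a solution $u_q\in H^1(\Omega)$.

Test the equation with $e^{2\epsilon\min(\rho_q,L)}u_q$. For small $\epsilon$, (2) absorbs the terms containing the gradient of the weight. Letting $L\to\infty$ bounds $e^{\epsilon\rho_q}u_q$ in $H^1$, uniformly in $q$. Thus $\sum u_q$ is a solution in $H^1_{ul}$. Testing with $e^{-2\epsilon\rho_0}u$ gives uniqueness. The mixed problem is treated in the same way.

*Step 2: the model wedge.* Let $D=(\text{sector of angle }\omega)\times\mathbb R^{n-2}$ and $D_1=D\cap B_1$. Let $H\in H^1(D_1)$ be harmonic with zero Neumann data on the faces. Separation of variables expands $H$ into homogeneous solutions that are orthogonal in $H^1(D_1)$.

Those with angular factor $\cos(j\pi\vartheta/\omega)$ have degree $j\pi/\omega$ plus a nonnegative integer. Those with $j=0$ are polynomials. Hence $H=Q'+H'$, where $Q'$ is a polynomial solution of degree at most $2$, and for $0<\theta<1$
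$$
|Q'|\lesssim\|H\|_{H^1(D_1)},\qquad \|H'(\theta\,\cdot)\|_{H^1(D_1)}\le\theta^\mu\|H\|_{H^1(D_1)},\qquad \mu=\min(3,\pi/\bar\omega)>2+\gamma. \tag{3}
$$

Consider the map $\mathcal J_0Q=(\Delta Q,\ \partial_{\nu_1}Q|_{\text{face }1},\ \partial_{\nu_2}Q|_{\text{face }2})$ on polynomials of degree at most $2$. We claim it is onto the triples formed by a constant and two affine functions.

Write $x=(x^\perp,x'')$ with $x^\perp\in\mathbb R^2$. Since $\nu_1,\nu_2$ are independent, the harmonic polynomials $a\cdot x^\perp$ and $(a\cdot x^\perp)x''_j$ produce all boundary data that are affine in $x''$. It remains to invert
$$
S\mapsto(\operatorname{tr}S,\ \nu_1\cdot S\tau_1,\ \nu_2\cdot S\tau_2)
$$
on symmetric $2\times2$ matrices, where $\tau_1,\tau_2$ are the directions of the two sides. A matrix in the kernel has both $\tau_i$ as eigenvectors. They are neither parallel nor orthogonal, so the matrix is scalar, and hence zero. This proves the claim. All constants are uniform, since $\omega$ stays in a compact subset of $(0,\pi/2)$.

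*Step 3: iteration at an edge point.* We use Campanato's method. Normalize the data and $\|u\|_{H^1_{ul}}$ to be at most $1$. Straighten both faces by a $C^{2,\gamma}$ chart whose differential at the point is an isometry. The equation becomes $\operatorname{div}(A\nabla u)=\tilde F$ in a neighbourhood of $0$ in $D$, with $A\in C^{1,\gamma}$ and $A(0)=I$. The conormal boundary conditions have $C^{1,\gamma}$ coefficients and data.

For a polynomial $Q$ of degree at most $2$, let $\mathcal JQ$ consist of $\operatorname{div}(A\nabla Q)(0)$ and the first-order Taylor polynomials of the two boundary expressions. Call $Q$ *adapted* if $\mathcal JQ$ equals the corresponding jet of the data. After a dilation by $r$, the map $\mathcal J$ becomes $\mathcal J_r=\mathcal J_0+O(r)$. It has a uniformly bounded right inverse for $r\le r_0$. In particular there is an adapted $Q_0$ of bounded size.

Let $r_i=\theta^ir_0$. Given an adapted $Q_i$, put
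$$
v=(u-Q_i)(r_i\,\cdot),\qquad a_i=r_i^{-2-\gamma}\|v\|_{H^1(D_1)}.
$$
Then $v$ solves a problem with matrix $I+O(r_i)$, Robin coefficient $O(r_i)$, and data of size $O((1+|Q_i|)r_i^{2+\gamma})$.

Let $H$ be harmonic, with zero Neumann data on the faces, and equal to $v$ on the spherical boundary. Testing with $v-H$ gives
$$
\|v-H\|_{H^1(D_1)}\lesssim r_i^{2+\gamma}(r_ia_i+1+|Q_i|).
$$
Take $Q'$ from (3). Since $\mathcal J_0Q'=0$, there is $Q''$ with $\mathcal J_{r_i}(Q'+Q'')=0$ and $|Q''|\lesssim r_i|Q'|$. Then $Q_{i+1}=Q_i+(Q'+Q'')(\cdot/r_i)$ is adapted, and
$$
a_{i+1}\le(C\theta^{\mu-2-\gamma}+C_\theta r_i)a_i+C_\theta(1+|Q_i|),\qquad |Q_{i+1}-Q_i|\le Cr_i^\gamma(a_i+1+|Q_i|).
$$
Choose $\theta$, and then $r_0$, so that the first bracket is at most $1/2$. Then $a_i\lesssim1+\max_{j\le i}|Q_j|$. Since $\sum r_i^\gamma<\infty$, both $|Q_i|$ and $a_i$ are bounded.

*Step 4: conclusion.* Let $x$ lie at small distance $\varrho$ from the edge. Use Step 3 at the nearest edge point, with $r_i$ a bounded multiple of $\varrho$. A ball of radius $c\varrho$ around $x$ meets at most one face. The classical Schauder theory, applied to $u-Q_i$ after scaling, bounds the $C^{2,\gamma}$ norm of $u$ on the concentric half ball, independently of $\varrho$.

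Two nearby points $x,x'$ are joined by chains of such balls whose radii increase geometrically up to $O(|x-x'|)$. Summing gives $|D^2u(x)-D^2u(x')|\lesssim|x-x'|^\gamma$. This proves (a).

*Step 5: part (b).* Homogeneous solutions of the mixed problem in $D$ have degree at least $\pi/(2\omega)>l+\gamma$. So $Q\mapsto(\Delta Q,\partial_\nu Q|_\Gamma)$ is injective on polynomials of degree at most $l$ that vanish on $\Sigma$. By counting dimensions, it is bijective onto pairs of polynomials of degrees at most $l-2$ and $l-1$. Repeat Steps 3 and 4 with jets of these orders, with $l+\gamma$ in place of $2+\gamma$, and with $Q'=Q''=0$. ∎

**Corollary 7.** *For $\xi\in C^{1,\gamma}(\overline\Omega;\mathbb R^n)$,*
$$
\|\xi\|_{1,\gamma}\lesssim\|\operatorname{div}\xi\|_\gamma+\|\operatorname{curl}\xi\|_\gamma+\|\xi\cdot\nu\|_{C^{1,\gamma}(\Sigma)}+\|\xi\cdot\nu\|_{C^{1,\gamma}(\Gamma)}+\|\xi\|_\gamma .
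$$

*Proof.* Write $\xi=v+\nabla\phi$ by Lemma 5, and apply Lemma 6(a) to $\phi$ with $c=1$. ∎

## 3. The constraint manifold

Define
$$
[\xi,\eta]_{jk}=\partial_j\xi\cdot\partial_k\eta-\partial_k\xi\cdot\partial_j\eta .
$$
For $C^1$ fields, $\operatorname{curl}((D\eta)^T\xi)=[\xi,\eta]$ in the sense of distributions. Hence $M^Tb\in Z$.

It follows that, for $X$ near the identity, $\mathcal C$ is a smooth map into $Z\times C^\gamma\times C^{1,\gamma}(\Gamma)$ times a finite-dimensional space (the symmetric matrices and $\mathbb R^\ell$). Each of its derivatives is bounded on bounded sets.

Fix a zero $(\mathrm{id},b_0,p_0)$ of $\mathcal C$ satisfying the Taylor condition, and call it the *base point*. Let $(X,b,p)$ be a zero of $\mathcal C$ close to it. Then $\kappa:=-\partial_\nu p$ is bounded below on $\Sigma$. By the extension operator and (G2), $X$ embeds $\overline\Omega$, and the fluid meets the solids only along $X(\Gamma)$.

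Let $N\in C^{1,\gamma}(\Gamma)$ be the unit normal of the displaced solid at $X(y)$. It depends smoothly on $X$. At the base point, $N=\nu$ on $\Gamma$, and $b_0=\kappa\nu$ on $\Sigma$ with $\kappa\in C^{1,\gamma}$. So Corollary 7 gives, by perturbation, for all $\xi\in Y$,
$$
\|\xi\|_Y\lesssim\|\operatorname{tr}(M^{-1}D\xi)\|_\gamma+\|[\xi,X]\|_\gamma+\|b\cdot\xi\|_{C^{1,\gamma}(\Sigma)}+\|N\cdot\xi\|_{C^{1,\gamma}(\Gamma)}+\|\xi\|_\gamma. \tag{4}
$$

We now compute $\ker D\mathcal C$. Let $(\xi,\beta,\dot p)$ be a variation of $(X,b,p)$. The three middle components of $D\mathcal C$ vanish exactly when, for some $z\in\mathbb R^\ell$,
$$
\xi=z\cdot e(X)\ \text{ on the bodies},\qquad \operatorname{tr}(M^{-1}D\xi)=0\ \text{ in }\Omega,\qquad N\cdot(\xi-z\cdot e(X))=0\ \text{ on }\Gamma. \tag{5}
$$
Call such $\xi$ *admissible*, and put $W=M^{-1}(\xi-z\cdot e(X))$ in $\Omega$.

Piola's identity gives $\operatorname{div}W=0$. Since $M^{-T}\nu$ is parallel to $N$, we have $W\cdot\nu=0$ on $\Gamma$. Also $M^Tb=\kappa\nu$ on $\Sigma$. Therefore
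$$
\int_\Omega W\cdot\nabla\phi=\int_\Sigma\phi\,W\cdot\nu,\qquad\quad b\cdot\xi=\kappa\,W\cdot\nu+b\cdot(z\cdot e(X))\ \text{ on }\Sigma. \tag{6}
$$
The first identity holds for Lipschitz $\phi$ that decay exponentially together with their gradient. It is justified by approximating $X$ and $\xi$ locally in $C^1$, with $M^{-1}$ written as the adjugate of $M$.

Define operators
$$
J(W,z)=MW\mathbf 1_\Omega+z\cdot e(X),\quad J^*\xi=\big(M^T\xi,\ \langle\xi,e_j(X)\rangle\big),\quad \mathsf H\xi=\big((Db)^T\xi,\ -\langle b,De_j(X)\xi\rangle\big).
$$
They are bounded in $L^2$, and $J^*J$ is uniformly positive. They commute with any weight that is a function of $\rho_q$, if the weight acts on $\mathbb R^\ell$ by its constant value on $B_R$.

Put $r=\dot p+b\cdot\xi\in C^{1,\gamma}$. The remaining linearized equations read
$$
J^*\beta-\mathsf H\xi+(\nabla r,0)=0,\qquad r=b\cdot\xi\ \text{ on }\Sigma. \tag{7}
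$$
Taking the curl gives
$$
[\beta,X]=[\xi,b]. \tag{8}
$$

Let $\mathcal A$ be the Banach space of pairs $(\xi,r)\in Y\times C^{1,\gamma}$ with $\xi$ admissible and $r=b\cdot\xi$ on $\Sigma$. Set
$$
A_{\lambda,s}(\xi,r)=\lambda J^*\xi-s\,\mathsf H\xi+(\nabla r,0)\in Z\times\mathbb R^\ell .
$$

**Lemma 8.** *There is $\lambda_0\ge1$ such that, for $\lambda\ge\lambda_0$, $0\le s\le1$ and $(\xi,r)\in\mathcal A$,*
$$
\|\xi\|_Y+\|r\|_{1,\gamma}\le C_\lambda\|A_{\lambda,s}(\xi,r)\|_{Z\times\mathbb R^\ell}.
$$
*This holds uniformly near the base point, and $C_\lambda$ is locally bounded in $\lambda$.*

*Proof.* Let $F=A_{\lambda,s}(\xi,r)$ and $\zeta=e^{-\epsilon\rho_q}$. Pair the equation with $\zeta^2(W,z)$. By (6), in $L^2$ norms,
$$
\lambda\|\zeta\xi\|^2+c\|\zeta r\|_{L^2(\Sigma)}^2\le C\|\zeta\xi\|\big(\|\zeta\xi\|+\|\zeta F\|+\epsilon\|\zeta r\|_{L^2(\Omega)}\big).
$$
By (2) and the equation,
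$$
\|\zeta r\|_{L^2(\Omega)}\lesssim\|\zeta r\|_{L^2(\Sigma)}+\lambda\|\zeta\xi\|+\|\zeta F\|.
$$
Take $\epsilon$ small and $\lambda_0$ large, and then the supremum over $q$. This gives $\|\xi\|_{ul}\lesssim\|F\|_\infty$.

The curl of the equation gives $\|[\xi,X]\|_\gamma\lesssim\lambda^{-1}(\|\xi\|_Y+\|F\|_{Z\times\mathbb R^\ell})$. The equation and (2) give $\|r\|_{1,\gamma}\lesssim\lambda\|\xi\|_\gamma+\|F\|_\gamma$. Insert these bounds and (5) into (4). For large $\lambda_0$,
$$
\|\xi\|_Y\lesssim\lambda\|\xi\|_\gamma+\|F\|_{Z\times\mathbb R^\ell}.
$$
Conclude with the interpolation inequality $\|\xi\|_\gamma\le\epsilon'\|\xi\|_Y+C_{\epsilon'}\|\xi\|_{ul}$. ∎

**Proposition 9.** *Near the base point, the zeros of $\mathcal C$ are smoothly parametrized by*
$$
w=\lambda_0(X-\mathrm{id})-(b-b_0)\in\mathcal O,
$$
*where $\mathcal O$ is a ball around $0$ in $Y$. Every derivative of $w\mapsto(X(w),b(w),p(w))$ is bounded on $\mathcal O$.*

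*The tangent space $\mathcal T_w=\{(X'(w)v,b'(w)v):v\in Y\}$ consists of the pairs $(\xi,\beta)$ satisfying (5) and (7) for some $r\in C^{1,\gamma}$. For $\lambda\ge\lambda_0$, the map $(\xi,\beta)\mapsto\lambda\xi-\beta$ is an isomorphism $\mathcal T_w\to Y$, with inverse smooth in $w$.*

*Proof.* We first work at the base point. Given $\alpha\in Z$, $\sigma\in C^\gamma$ and $h\in C^{1,\gamma}(\Gamma)$, we can solve
$$
\lambda_0\xi+\nabla r=\alpha,\qquad \operatorname{div}\xi=\sigma,\qquad \xi\cdot\nu|_\Gamma=h,\qquad r|_\Sigma=\kappa\,\xi\cdot\nu \tag{9}
$$
with $\xi,r\in C^{1,\gamma}(\overline\Omega)$. Indeed, write $\alpha=v+\nabla\phi$ by Lemma 5. Put $r=\phi+u$ and $\lambda_0\xi=v-\nabla u$. Then (9) becomes
$$
\Delta u=\operatorname{div}v-\lambda_0\sigma,\qquad \partial_\nu u|_\Gamma=v\cdot\nu-\lambda_0h,\qquad \Big(\partial_\nu u+\frac{\lambda_0}\kappa u\Big)\Big|_\Sigma=v\cdot\nu-\frac{\lambda_0}\kappa\phi,
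$$
which Lemma 6(a) solves in $C^{2,\gamma}$.

Taking $\sigma=h=0$ shows that the first component of $A_{\lambda_0,0}$ maps $\mathcal A\cap\{z=0\}$ onto $Z$. Since $(e_j,b_0\cdot e_j)\in\mathcal A$, the kernel of this component in $\mathcal A$ has dimension at least $\ell$. By Lemma 8, the second component is injective on that kernel, and therefore maps it onto $\mathbb R^\ell$. So $A_{\lambda_0,0}$ is bijective. By Lemma 8 and the method of continuity, so is $A_{\lambda_0,1}$.

Let $\Phi=(w,\mathcal C)$. To solve $D\Phi(\xi,\beta,\dot p)=\text{data}$, first remove the data in the three middle components of $\mathcal C$. This is done by choosing $\xi$ on the bodies and then using (9). Next eliminate $\beta=\lambda_0\xi-\dot w$. What remains is an equation for $A_{\lambda_0,1}(\xi,r)$. Thus $D\Phi$ is bijective.

The inverse function theorem gives the parametrization and the tangent space. On a small ball, $(D\Phi)^{-1}$ and each derivative of $\Phi$ are bounded, so each derivative of $\Phi^{-1}$ is bounded.

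Finally, if $(\xi,\beta)\in\mathcal T_w$, then $A_{\lambda,1}(\xi,r)=J^*(\lambda\xi-\beta)$. Lemma 8 therefore bounds $(\xi,\beta)$ by $\lambda\xi-\beta$. The map is bijective for $\lambda=\lambda_0$, and hence for all $\lambda\ge\lambda_0$ by the method of continuity. In the coordinate $v$ it is $I+(\lambda-\lambda_0)X'(w)$, which is smooth in $w$. ∎

Near the base point, (1) is now the single equation
$$
\mathcal G(w):=\partial_t^2X(w)-b(w)+\mathbf g=f .
$$

## 4. The linearized evolution

The derivative of $\mathcal G$ is $L_wv=\xi_{tt}-\beta$, where $(\xi,\beta)=(X'(w)v,b'(w)v)$.

Let $T\le T_*$. Let $C_0^k$ be the set of functions in $C^k([0,T];Y)$ whose derivatives of order at most $k$ vanish at $0$. We extend them by zero to $t<0$. The Landau–Kolmogorov interpolation inequalities then hold with constants independent of $T$.

For a parameter $\Lambda\ge1$ and a spatial norm $E$, put
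$$
|u|_{k,E}(t)=\max_{j\le k}\ \Lambda^{-j}\sup_{s\le t}\|\partial_t^ju(s)\|_E .
$$
We omit $E$ when $E=Y$, and $t$ when $t=T$. When $\Lambda=1$ we write $\|u\|_k$. Consider the hypothesis
$$
w\in C^{k+2}([0,T];\mathcal O),\qquad |w_t|_k+|w_{tt}|_k\le A. \tag{$H_k$}
$$
Under $(H_k)$, the chain rule bounds the coefficients $M^{\pm1},b,N,\kappa^{\pm1},J,\mathsf H$, and their first two time derivatives, in the corresponding norms $|\cdot|_k$. Constants in this section may depend on $k$, $A$ and $T_*$, but not on $\Lambda$ or $T$.

**Proposition 10.** *(a) Assume $(H_{k+m})$ and let $f\in C_0^{k+m}$. There is $v\in C_0^k$ with $L_wv=f$ and*
$$
|v|_j\lesssim\Lambda^m|f|_{j+m}\qquad(j\le k).
$$
*If the assumptions hold for every $k$, one $v$ works for all $k$.*

*(b) Assume $(H_m)$ with $\Lambda=1$. Then $\|v\|_0\lesssim\|L_wv\|_m$ for all $v\in C_0^{m+2}$.*

*Proof.* For small $h>0$, let $\tau u(t)=u(t-h)$ and $\delta=(1-\tau)/h$. Consider
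$$
\delta^2\xi-\beta=f,\qquad (\xi,\beta)(t)\in\mathcal T_{w(t)},\qquad \xi=0\ \text{ for }t\le0. \tag{10}
$$
Time remains continuous, so $\delta$ commutes with $\partial_t$. By Proposition 9 with $\lambda=h^{-2}$, (10) is uniquely solvable in finitely many steps of length $h$. The solution is as regular in time as $w$ and $f$.

Differences of coefficients will only multiply correspondingly shifted unknowns, so no values of $w$ at negative times are needed. We claim that under $(H_{k+2n+5})$, uniformly for small $h$,
$$
|\xi|_k\lesssim\Lambda^{2n+5}|f|_{k+2n+5}. \tag{11}
$$

*Step 1: weighted energy.* Write $\xi=J\Theta$ with $\Theta=(W,z)$. Put $V=\delta W$ and $U=(\Theta,\delta\Theta,r|_\Sigma)$. We have
$$
\delta^2\xi=J\delta^2\Theta+2(\delta J)\tau\delta\Theta+(\delta^2J)\tau^2\Theta .
$$
Insert this into (7). Also divide the boundary relation in (6) by $\kappa$ and apply $\delta$. The result is
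$$
G\,\delta U+\big(0,\ (\nabla r,0),\ -V\cdot\nu\big)=F,\qquad G=\operatorname{diag}(I,J^*J,\kappa^{-1}). \tag{12}
$$
Here $F$ is linear in $f,U,\tau U,\tau^2U$. Its coefficients commute with the weights and, as operators on $L^2$, are bounded in $|\cdot|_k$.

For $0\le l\le n+1$ and $0<\epsilon\le h$, put
$$
\zeta_l=\rho_q^{\,l}e^{-\epsilon\rho_q},\qquad \mathcal N_{k,l}(t)=|\zeta_lU|_{k,L^2}(t).
$$
These norms are finite, since all the functions involved are bounded.

Apply $\Lambda^{-i}\partial_t^i$ to (12), for $i\le k$, and denote the differentiated unknowns by $U_i,V_i,r_i$. Since $\delta U$ is an average of $U_t$, the commutator with $G$ has weighted norm $O(\mathcal N_{k,l})$. Now pair with $\zeta_l^2U_i$. The first identity in (6) does not involve time, so it holds for $V_i$. It gives
$$
\int_\Omega\zeta_l^2\,\nabla r_i\cdot V_i-\int_\Sigma\zeta_l^2\,r_i\,V_i\cdot\nu=-\int_\Omega r_i\,V_i\cdot\nabla(\zeta_l^2).
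$$
By positivity of $G$, in the weighted product,
$$
2(G\delta U_i,U_i)\ge\delta(GU_i,U_i)-((\delta G)\tau U_i,\tau U_i).
$$
Consequently
$$
\delta(GU_i,U_i)\lesssim\mathcal N_{k,l}^2+|\zeta_lf|^2_{k,L^2}+|r\nabla\zeta_l|^2_{k,L^2(\Omega)}. \tag{13}
$$

By (2) and the middle row of (12),
$$
|\zeta_lr|_{k,L^2(\Omega)}\lesssim|\zeta_l\delta U|_{k,L^2}+\mathcal N_{k,l}+|\zeta_lf|_{k,L^2}.
$$
The first term on the right is at most $\Lambda\mathcal N_{k+1,l}$, and also at most $2h^{-1}\mathcal N_{k,l}$. We have $|\nabla\zeta_l|\le l\zeta_{l-1}+\epsilon\zeta_l$. Use the first bound for $\zeta_{l-1}$ and the second for $\epsilon\zeta_l$. Since $\epsilon\le h$,
$$
|r\nabla\zeta_l|_{k,L^2(\Omega)}\lesssim\mathcal N_{k,l}+l\Lambda\,\mathcal N_{k+1,l-1}+|\zeta_lf|_{k,L^2}.
$$

Sum (13) over the times $t,t-h,\dots$ and apply the discrete Gronwall lemma. This gives
$$
\mathcal N_{k,l}\lesssim|\zeta_lf|_{k,L^2}+l\Lambda\,\mathcal N_{k+1,l-1}.
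$$
By induction on $l$,
$$
\mathcal N_{k,l}\lesssim\Lambda^l|\zeta_lf|_{k+l,L^2}. \tag{14}
$$

*Step 2: summing over cells.* Split $f=\sum_qf_q$ by a lattice partition of unity, assigning the body part to $q=0$. Let $\xi_q$ solve (10) with source $f_q$. By (14) with $l=0$, we have $\xi=\sum\xi_q$ in an exponentially weighted $L^2$ space.

Apply (14) to $\xi_q$ with $l=n+1$, and let $\epsilon\to0$. This gives
$$
|\rho_q^{\,n+1}\xi_q|_{k,L^2}\lesssim\Lambda^{n+1}|f|_{k+n+1}.
$$
Since $\sum_q\rho_q^{-n-1}$ is bounded,
$$
|\xi|_{k,ul}\lesssim\Lambda^{n+1}|f|_{k+n+1}. \tag{15}
$$

*Step 3: Hölder estimate.* By (8), (10) and the discrete Leibniz rule,
$$
\delta^2[\xi,X]=[f,X]+[\xi,b]+2\,\delta[\tau\xi,\delta X]-[\tau^2\xi,\delta^2X].
$$
Summing twice gives
$$
|[\xi,X]|_{k,C^\gamma}(t)\lesssim|f|_k+h\sum_{j\ge0}|\xi|_k(t-jh).
$$
By (7), (10) and (2),
$$
|r|_{k,C^{1,\gamma}}\lesssim|\xi_{tt}|_{k,C^\gamma}+|\xi|_{k,C^\gamma}+|f|_k .
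$$
Apply (4) to $\Lambda^{-i}\partial_t^i\xi$. Use the time derivatives of (5), of $[\xi,X]$, and of the relation $b\cdot\xi=r$ on $\Sigma$. The commutators are bounded by $|\xi|_{i-1}(t)$, so they are handled by induction on $i$. The discrete Gronwall lemma now gives
$$
|\xi|_k\lesssim|f|_k+|\xi_{tt}|_{k,C^\gamma}+|\xi|_{k,C^\gamma}. \tag{16}
$$

*Step 4: interpolation.* For $u\in C_0^{n+4}$ and $\epsilon'>0$ we claim
$$
\sup_t\big(\|u_{tt}\|_\gamma+\|u\|_\gamma\big)\le\epsilon'\sup_t\|u\|_Y+C_{\epsilon'}\max_{j\le n+4}\sup_t\|\partial_t^ju\|_{ul}. \tag{17}
$$
Only the fluid part of $u_{tt}$ needs an argument. Extend $u$ to $\mathbb R^n$ and let $u^j$ be its dyadic blocks. Then
$$
\|u^j\|_\infty\lesssim2^{-j(1+\gamma)}\|u\|_Y,\qquad \|\partial_t^{n+4}u^j\|_\infty\lesssim2^{jn/2}\|\partial_t^{n+4}u\|_{ul}.
$$
Interpolation in time gives
$$
2^{j\gamma}\|u^j_{tt}\|_\infty\lesssim2^{-j\frac{2-2\gamma}{n+4}}\big(\sup_t\|u\|_Y\big)^{\frac{n+2}{n+4}}\big(\sup_t\|\partial_t^{n+4}u\|_{ul}\big)^{\frac2{n+4}}.
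$$
Summing in $j$ and using Young's inequality proves (17).

Apply (17) to $\Lambda^{-i}\partial_t^i\xi$ in (16), and absorb the small term. We get
$$
|\xi|_k\lesssim|f|_k+\Lambda^{n+4}|\xi|_{k+n+4,ul}.
$$
Together with (15), this proves (11).

*Step 5: conclusion.* For (a), use (11) up to order $k+3$, noting that $m=2n+5+3$. By Arzelà–Ascoli, along a sequence $h\to0$, the solutions $(\xi,\beta,r)$ of (10) converge in $C^1$ locally in space, uniformly in time. The bounds pass to the limit, as do (5) and (7).

The limit has $\xi\in C_0^{k+2}$ and $\xi_{tt}-\beta=f$. Set $v=\lambda_0\xi-\beta$. Then
$$
|v|_j\lesssim\Lambda^2|\xi|_{j+2}+|f|_j\lesssim\Lambda^m|f|_{j+m}.
$$
The same limit inherits all higher bounds that are available.

For (b), the pair $(\xi,\beta)$ associated with $v$ solves (10) with source $f_h=\delta^2\xi-\beta$. This source tends to $L_wv$ in $C^m$. Apply (11) with $k=2$ and let $h\to0$. ∎

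## 5. The nonlinear equation

Write $\mathcal G(w+v)=\mathcal G(w)+L_wv+\mathcal Q_w(v)$. Let $w$ and $w+v$ take values in $\mathcal O$ and be bounded in $C^{j+2}$, with $v\in C_0^{j+2}$. Taylor's formula and interpolation give
$$
\|\mathcal Q_w(v)\|_j\lesssim\sum_{i+i'\le j+2}\|v\|_i\|v\|_{i'}\lesssim\|v\|_0\|v\|_{j+2}. \tag{18}
$$

**Lemma 11.** *Given $A$ and $T_*$, there are $\eta,C>0$ with the following property. Let $w,w'$ take values in $\mathcal O$ and have $C^{m+2}$ norms at most $A$. If $w'-w\in C_0^{m+2}$ and $\|w'-w\|_{m+2}\le\eta$, then*
$$
\|w'-w\|_0\le C\|\mathcal G(w')-\mathcal G(w)\|_m .
$$

*Proof.* Apply Proposition 10(b) to $v=w'-w$, and absorb the remainder by (18). ∎

**Lemma 12.** *Let $2\le k<\infty$ and $K'=36(k+m)$. Given $A,T_*,\eta>0$, there is $\epsilon_*>0$ with the following property. Let $w_0$ and $f$ be smooth on $[0,T]$, where $T\le T_*$ and $w_0$ takes values in $\frac12\mathcal O$. Suppose*
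$$
\|w_0\|_{K'+2}+\|f\|_{K'}\le A,\qquad \mathcal G(w_0)-f\in C_0^{K'},\qquad \|\mathcal G(w_0)-f\|_0\le\epsilon_* .
$$
*Then there is $w\in w_0+C_0^k$ with $\mathcal G(w)=f$ and $\|w-w_0\|_k\le\eta$. If $\mathcal G(w_0)-f\in C_0^\infty$, then $w$ is smooth.*

*Proof.* Take a Schwartz function $\psi$ supported in $[0,\infty)$, with integral $1$ and all higher moments zero. (Smooth the function of [St, Ch. VI, §3.2, Lemma 1] by a multiplicative convolution.) Let $S_\theta$ be convolution in time with $\theta\psi(\theta\,\cdot)$. It maps $C_0^l$ into $C_0^\infty$, and for $\theta\ge1$ and $l\ge2$,
$$
\|S_\theta v\|_j\lesssim\theta^{(j-l)_+}\|v\|_l,\qquad \|v-S_\theta v\|_2\lesssim\theta^{2-l}\|v\|_l .
$$

Put $a=9(k+m)$, so that $K'=4a$. Take $\theta_0$ large, $\theta_{i+1}=\theta_i^{3/2}$ and $\epsilon_*=\theta_0^{-a}$. Define
$$
R_i=\mathcal G(w_i)-f,\qquad L_{w_i}v_i=-R_i,\qquad w_{i+1}=w_i+S_{\theta_{i+1}}v_i,
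$$
with $v_i$ given by Proposition 10(a). Let $\epsilon_i=\|R_i\|_0$. We prove by induction that
$$
\epsilon_i\le\theta_i^{-a},\qquad \|v_i\|_k\le\theta_i^{-1}.
$$

Assume the first bound at step $i$ and the second at all earlier steps. Then $\|w_i-w_0\|_k\lesssim\theta_0^{-1}$, so $w_i$ takes values in $\mathcal O$. Also $\|w_i-w_0\|_j\le C_j\theta_i^{(j-2)_+}$ for every $j$.

Take $\Lambda=\theta_i$. Then $(H_{K'})$ holds, $R_i\in C_0^{K'}$ and $|R_i|_{K'}\lesssim1$, with constants independent of $i$ and $\theta_0$. Since $K'\ge8(k+m)$, interpolation gives $|R_i|_{k+m}\lesssim\epsilon_i^{7/8}$. By Proposition 10,
$$
\|v_i\|_k\lesssim\theta_i^{k+m}\epsilon_i^{7/8},\qquad \|v_i\|_{K'-m}\lesssim\theta_i^{K'}. \tag{19}
$$
The first estimate gives $\|v_i\|_k\le\theta_i^{-1}$ for large $\theta_0$.

Next,
$$
R_{i+1}=\mathcal Q_{w_i}(S_{\theta_{i+1}}v_i)-L_{w_i}(v_i-S_{\theta_{i+1}}v_i).
$$
By (18), (19) and $\|L_{w_i}v\|_0\lesssim\|v\|_2$,
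$$
\epsilon_{i+1}\lesssim\theta_i^{2a/9}\epsilon_i^{7/4}+\theta_i^{3+3m/2-K'/2}. \tag{20}
$$
Both terms are at most $\theta_i^{-3a/2-1}$. For large $\theta_0$, this closes the induction. The sequence $w_i$ converges in $C^k$ to the required solution.

Now suppose $R_0\in C_0^\infty$. Then (20) holds with $K'$ replaced by any larger integer, at the cost of a larger constant. If $\epsilon_i=O(\theta_i^{-a'})$ with $a'\ge a$, it follows that $\epsilon_i=O(\theta_i^{-55a'/54})$. Hence $\epsilon_i$ decays faster than every power of $\theta_i$. The first estimate in (19) likewise holds with any $l$ in place of $k$. So $\sum\|v_i\|_l<\infty$ for all $l$, and $w$ is smooth. ∎

## 6. Proofs of the results

**The initial jets.** Write $X_j=\partial_t^jX(0)$ and $p_j=\partial_t^jp(0)$. For $j\ge2$, differentiate the three middle components of $\mathcal C$ $j$ times at $t=0$, and the other two $j-2$ times. This prescribes
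$$
X_j+\nabla p_{j-2},\qquad \operatorname{div}X_j,\qquad \nu\cdot(X_j-X_j^{(i)})|_{\Gamma_i},\qquad \operatorname{sym}DX_j^{(i)},\qquad \langle X_j,e_l\rangle \tag{21}
$$
in terms of $X_0,\dots,X_{j-1}$ and their first spatial derivatives.

System (21) has at most one solution in $Y\times\mathcal P$. Indeed, the difference $(\xi,\dot p)$ of two solutions has $\xi$ admissible at the identity, and $J^*\xi+(\nabla\dot p,0)=0$. Pair this with $\zeta^2(W,z)$, where $\zeta=e^{-\epsilon\rho_0}$. By (6) and (2),
$$
\|\zeta\xi\|^2_{L^2}\lesssim\epsilon\|\zeta\dot p\|_{L^2}\|\zeta\xi\|_{L^2}\lesssim\epsilon\|\zeta\xi\|_{L^2}^2 .
$$
For small $\epsilon$, this forces $\xi=0$ and $\dot p=0$.

**Proof of Theorem 1.** *Existence.* Put $b^a=X^a_{tt}+\mathbf g$, and take $(\mathrm{id},b^a(0),p^a(0))$ as the base point. Let
$$
w^a=\lambda_0(X^a-\mathrm{id})-(b^a-b_0).
$$
Then $\Phi(X^a,b^a,p^a)=(w^a,O(t^{K+1}))$. Hence $X(w^a)-X^a$ and $b(w^a)-b^a$ are smooth and $O(t^{K+1})$. It follows that $\mathcal G(w^a)\in C_0^{K-2}$.

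For small $T$, the function $w^a$ takes values in $\frac14\mathcal O$, and $\|\mathcal G(w^a)\|_0\le\epsilon_*/2$. Lemma 12 gives a solution $w=w^a+v$ with $v\in C_0^k$. Then $(X(w),p(w))$ solves (1) with the required data. If $k=\infty$, use Lemma 12 with $k_0$, together with its last assertion.

*Uniqueness.* By (21), a second solution has the same time derivatives at $0$ up to order $k_0=m+4$. For a short time it therefore lies in the chart of Proposition 9. Its coordinate $w'$ satisfies $w'-w\in C_0^{m+2}$. On a shorter interval $\|w'-w\|_{m+2}$ is small, so Lemma 11 gives $w'=w$ there. The same argument applies at any time up to which the two solutions agree. Hence they agree on $[0,T]$.

*Dependence on the data.* The second formal solution gives $\tilde w^a$ with $\|\tilde w^a-w^a\|_K\lesssim d$. For small $d$, Lemma 12 applies on the same interval and gives a solution $\tilde w^a+\tilde v$. If $\eta$ was chosen small in Lemma 12, then Lemma 11 applies to $w^a+v$ and $w^a+\tilde v$. It yields
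$$
\|v-\tilde v\|_0\lesssim\|\mathcal G(w^a+\tilde v)-\mathcal G(\tilde w^a+\tilde v)\|_m\lesssim d .\qquad∎
$$

**Proof of Theorem 2.** Let $K=K(k_0)$. The assumptions on $u_0$ give the three middle constraints to first order. We solve (21) for $2\le j\le K+2$ by induction, with $X_j\in C^{K+3-j,\gamma}$. At step $j$, the prescribed quantities lie in $C^{K+3-j,\gamma}$.

The fourth condition fixes $X_j$ on the bodies up to a term $z\cdot e$. For each $z$, the first three conditions form a mixed problem for $p_{j-2}$. Lemma 6(b) solves it in $C^{K+4-j,\gamma}$, because $K+2+\gamma<\pi/(2\bar\omega)$.

The last condition is then a square linear system for $z$. It is injective by the uniqueness for (21), and hence solvable. The Taylor polynomials with these coefficients form a formal solution of order $K$. ∎

**Proof of Theorem 3.** Take the equilibrium as the base point, so that $\mathcal G(0)=0$ and $\kappa=g$.

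For part 1, Proposition 10 gives $v\in C_0^\infty$ with $L_0v=f$. Then $\mathcal G(\varepsilon v)-\varepsilon f$ lies in $C_0^\infty$ and is $O(\varepsilon^2)$ in every $C^j$. Lemma 12, with $k=m+2$, gives a smooth solution $w$. Lemma 11 gives $\|w-\varepsilon v\|_0=O(\varepsilon^2)$. Hence $X(w)=\mathrm{id}+\varepsilon X'(0)v+O(\varepsilon^2)$.

For part 2, choose a smooth $\chi(t)$ that vanishes near $-1$ and equals $1$ for $t\ge0$. Then $\chi\xi$ solves the linearized problem with force $2\chi'\xi_t+\chi''\xi$, which vanishes for $t\ge0$. By Proposition 10(b), it is the only smooth solution vanishing to infinite order at $t=-1$. Apply part 1 on $[-1,T]$ and restrict to $[0,T]$. ∎

**Proof of Proposition 4.** This is a dynamic form of the right-angle observation in [ABZ]. Since $\mathbf g$ and $f$ are constant in space, the curl of the momentum equation gives $\partial_t[X_t,X]=[X_{tt},X]=0$. The fluid starts from rest, so $[X_t,X]=0$.

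The first component of $X$ vanishes on the wall. At the origin we therefore have
$$
\partial_1X=(m_{11},m_{21}),\qquad \partial_2X=(0,m_{22}),\qquad m_{11}m_{22}=1.
$$
The identity $[X_t,X]=0$ says that $m_{21}/m_{22}$ is constant in time. Hence $m_{21}=0$.

Since $p=0$ on $\Sigma$, we have $\partial_1p=0$ at the origin. The first component of $M^Tb+\nabla p=0$ there becomes $m_{11}\varphi(t)=0$. ∎
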